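\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Branch points of area minimising hypersurfaces mod $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, for every even $p\geq6$, area minimising hypersurfaces mod $p$ can have branch points, already in $\R^3$. This answers a question left open by Minter and Stanbury \cite{MS26}.
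The sheets need not extend smoothly across the branch point. They can fail to be $C^{3,1}$ in dimension two, and they can fail to be $C^{2,\alpha}$, for any given $\alpha>0$, in higher dimensions.
The examples come from a general existence theorem: every tangent function at a flat point whose nodal cone has an isolated singularity is attained by a minimiser. In dimension two this covers all tangent functions.
\end{abstract}

\paragraph{Introduction.}
A singular point of an area minimising hypersurface mod $p$ is \emph{flat} if some tangent cone there is a hyperplane with multiplicity.
Following \cite{MS26}, we call a flat singular point a \emph{branch point} if the hypersurface is not, near that point, a finite sum of minimal graphs.
The purpose of this paper is to show that branch points exist.

There are no flat singular points when $p=2$ or $p$ is odd (see \cite{Whi86}).
When $p=4$ they occur, but White's decomposition theorem \cite{Whi79} shows that they are never branch points.
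For $p=2Q\geq6$ much is known about what a flat point must look like.
Minter and Wickramasekera \cite{MW24} proved that the hypersurface is locally a Lipschitz $Q$-valued graph.
De~Lellis, Hirsch, Marchese, Spolaor and Stuvard \cite{DHMSS22} showed that the tangent functions are built from harmonic polynomials, and that the flat singular set of an $n$-dimensional minimiser has dimension at most $n-2$ (see also \cite{KMW26}).
Skorobogatova, Spolaor and Stuvard \cite{SSS25} described two-dimensional minimisers near a flat point as perturbations of these tangent functions.

Two recent results exclude branching under extra hypotheses.
Minter and Stanbury \cite{MS26} did so when all classical singularities are immersed.
Luchese \cite{Luc26} proved that any stationary sum of $C^{1,\alpha}$ graphs is a sum of minimal graphs.
Minter and Stanbury point out that no example of a branch point was known, and that the branched stable hypersurfaces of \cite{SW07} do not have the orientation required of a minimiser mod $p$.
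They regard an example as plausible, but do not expect it to be ``genuinely'' branched.

Theorem~\ref{thm:branch} below gives examples for every even $p\geq6$, so White's theorem is sharp in $p$.
The examples also lose analyticity at the branch point, as a genuine branch point would: the support cannot even be enlarged to a finite union of smooth hypersurfaces.
The mechanism is different from that of $\operatorname{Re}z^{3/2}$, since the leading term is polynomial on each sheet and the sheets are not permuted around the point.
In dimension two the loss comes from a logarithmic resonance at order four.
In higher dimensions it comes from terms of non-integer degree, which can be irrational and arbitrarily close to two.

The proof has two parts.
We first solve a free boundary problem for $2Q$ families of minimal sheets, using weighted H\"older spaces on a cone in the manner of Caffarelli, Hardt and Simon \cite{CHS84}.
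We then show that the solution minimises area mod $p$.
For this we use the paired calibrations of Lawlor and Morgan \cite{LM94} and Brakke \cite{Bra91}; see \cite{FHLS22} for a local version for planar networks.
Our vector fields are not quite a calibration, because their length can exceed one.
The main point is that a competitor profits from this defect only where it reverses the orientation of all $Q$ sheets, and that a Hardy inequality for its signed thickness makes the reversal cost more than it gains.
Polynomials whose nodal set is singular away from the origin are not treated here.

\paragraph{Statement on the use of AI.}
The arguments and the text of this paper were produced by an AI system.

\paragraph{Main results.}
We write $B_\rho$ for the ball of radius $\rho$ about the origin in $\R^n$, and $r=|x|$ for $x\in\R^n$.

\begin{theorem}\label{thm:branch}
Let $p\geq6$ be even, and suppose that either
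\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $n=2$, $j=3$ and $\alpha=1$; or
\item $n\geq3$, $j=2$ and $0<\alpha<1$.
\end{enumerate}
Then there is an $n$-dimensional area minimising current $T$ mod $p$ in a cylinder $B_\rho\times\R$, whose only flat singular point is the origin, with the following property.
In no neighbourhood of the origin is $\spt T$ contained in a finite union of properly embedded $C^{j,\alpha}$ hypersurfaces.
In particular, the origin is a branch point.
\end{theorem}

By slicing, the product of the example in (i) with $\R^{n-2}$ is also minimising.
Thus the dimension bound $n-2$ is attained by branch points.

We deduce Theorem~\ref{thm:branch} from a general existence result.
Let $n,Q\geq2$ and $p=2Q$.
A \emph{model} consists of:
\begin{itemize}[nosep]
\item a homogeneous harmonic polynomial $h$ on $\R^n$ of degree $d\geq2$, with $\nabla h\neq0$ away from the origin;
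\item for each component $D$ of $\{h\neq0\}$, a vector $c^D\in\R^Q$ with
\[
c^D_1\leq\dots\leq c^D_Q,\qquad \sum_a c^D_a=0,\qquad \sum_a(c^D_a)^2=1.
\]
\end{itemize}
We set $\Gamma_0=\{h=0\}$, write $\epsilon_D$ for the sign of $h$ on $D$, and put $H^D_a=\epsilon_Dc^D_ah$.
Thus $H_a^D$ is a polynomial which equals $c_a^D|h|$ on $D$.
Up to normalisation, and apart from the condition on $\nabla h$, the functions $(c^D_a|h|)_a$ are the tangent functions of \cite{DHMSS22}.
That condition always holds when $n=2$, and by Sard's theorem it holds for almost every $h$ when $n\geq3$.

Let $\one=(1,\dots,1)\in\R^Q$.
A \emph{perturbation of order $\sigma$} is a function $v^0$, possibly zero, which on each $D$ has the following properties.
It is harmonic and homogeneous of degree $d+\sigma$, it vanishes continuously on $\partial D$, it takes values in $\{\one,c^D\}^\perp\subset\R^Q$, and $v^0_a=v^0_b$ whenever $c^D_a=c^D_b$.

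\begin{theorem}\label{thm:main}
Fix a model, a number $0<\sigma<2d-2$ and a perturbation $v^0$ of order $\sigma$.
There are $\rho>0$, $\sigma'>\sigma$, a bi-Lipschitz map $\Phi$ from a neighbourhood of $0$ onto $B_\rho$ with $|\Phi(x)-x|\leq Cr^{1+\sigma}$, and Lipschitz functions $u_1\leq\dots\leq u_Q$ on $B_\rho$, with the following properties.
Put $\Gamma=\Phi(\Gamma_0)$ and $\Omega^\pm=\Phi(\{\pm h>0\})$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item The $u_a$ coincide on $\Gamma$. On each $\Phi(D)$ they solve the minimal surface equation and are $C^3$ up to $\Gamma\setminus\{0\}$. There $u_a=u_b$ if $c_a^D=c_b^D$, and $u_a<u_b$ if $c_a^D<c_b^D$.
\item On $\Phi(D)$ we have $|\nabla^l(u_a-H^D_a)|\leq Cr^{d+\sigma-l}$ for $0\leq l\leq3$, and
\[
(u_a-H_a^D)\circ\Phi=v^0_a+O(r^{d+\sigma'}).
\]
\item The sum $T$ of the graphs of the $u_a$, oriented upwards over $\Omega^+$ and downwards over $\Omega^-$, is area minimising mod $p$ in $B_\rho\times\R$.
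\end{enumerate}
The origin is a flat singular point of $T$, and all other singular points are classical.
\end{theorem}

If two adjacent domains $D,D'$ satisfy $c^{D'}_a\neq-c^D_{Q+1-a}$ for some $a$, then by (ii) the slopes of the sheets do not match across $\Gamma$, and the origin is a branch point.
For $Q\geq3$ this can be arranged for every $h$.
For $Q=2$ it cannot, in agreement with \cite{Whi79}.

Below, $C$ and $\kappa$ denote positive constants depending only on the model, $\sigma$ and $v^0$.
We decrease $\rho$ whenever convenient.
Before proving Theorem~\ref{thm:main} we establish three preliminary results.
The first concerns the linearised problem.

For a function $f$ given on each $\overline D\setminus\{0\}$, possibly with different traces on the two sides of $\Gamma_0$, set
\[
\|f\|_{l,\beta}=\max_D\,\sup_{R>0}R^{-\beta}\|f(R\,\cdot)\|_{C^{l,1/2}(\overline D\cap\{1/2\leq r\leq2\})}.
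\]
We use the analogous norm for functions on $\Gamma_0\setminus\{0\}$.
An $\R^Q$-valued function $v$ decomposes on each $D$ as
\[
v=m\one+\epsilon_D\,\eta\,c^D+v^\perp,\qquad v^\perp\perp\one,c^D,
\]
with scalar functions $m$ and $\eta$.
Let $\cX_\beta$ be the Banach space of those $v$ with $\|v\|_{3,\beta}<\infty$ such that $m$ and $\eta$ are continuous across $\Gamma_0$, $v^\perp=0$ on $\Gamma_0$, and $v_a=v_b$ on $D$ whenever $c_a^D=c_b^D$.
Let $N_0=\nabla h/|\nabla h|$, let $[\,\cdot\,]$ denote the jump from the negative side to the positive side, and define
\[
Lv=\bigl(\Delta v,\ [\partial_{N_0}m],\ [\partial_{N_0}\eta]\bigr).
\]
This takes values in the space $\cY_\beta$ of triples $(f,g_1,g_2)$ with $\|f\|_{1,\beta-2}+\|g_1\|_{2,\beta-1}+\|g_2\|_{2,\beta-1}<\infty$ and $f_a=f_b$ on $D$ whenever $c_a^D=c_b^D$.

\begin{lemma}[The linear problem]\label{lem:linear}
For all $\beta>0$ outside a discrete set, $L:\cX_\beta\to\cY_\beta$ has a bounded linear right inverse.
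\end{lemma}

\begin{proof}
The system decouples.
Each of $m$ and $\eta$ solves a Poisson equation on $\R^n\setminus\{0\}$ whose right-hand side is a function plus a single layer on $\Gamma_0$.
Each component of $v^\perp$ solves a Dirichlet problem on $D$.
We assume that $\beta$ is not an integer and that $\beta(\beta+n-2)$ is not a Dirichlet eigenvalue of any $D\cap S^{n-1}$.
The argument is then the standard one for conical domains (see \cite{MP78}).

Expand in eigenfunctions of $S^{n-1}$, respectively of $D\cap S^{n-1}$.
In the variable $\log r$ this gives ordinary differential equations with constant coefficients, whose characteristic roots stay a positive distance from $\beta$.
Suppose the data have norm at most one and are supported where $r$ is comparable to $R$.
Solving each equation with the Green's function that decays relative to $r^\beta$, we obtain a solution whose $L^2$ average on the annulus of radius $R'$ is at most
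\[
C(R')^\beta\min\{R/R',R'/R\}^{\kappa}.
\]
For general data we sum these solutions over a dyadic partition of unity.
Since $\Gamma_0\setminus\{0\}$ is smooth, the local Schauder estimates for the Dirichlet and transmission problems \cite{ADN64} turn the resulting $L^2$ bounds into a bound for $\|v\|_{3,\beta}$.
The equalities between components are preserved by linearity.
\end{proof}

The second result produces the sheets.
We write
\[
A_a=\frac{\nabla u_a}{\sqrt{1+|\nabla u_a|^2}},\qquad G(A)=\sqrt{1-|A|^2},\qquad \nu_a=(-A_a,G(A_a)),
\]
so that $\nu_a$ is the upward unit normal of the graph of $u_a$.
The \emph{signed thickness} is the function $\omega=\pm(u_Q-u_1)$ on $\Omega^\pm$, extended by zero on $\Gamma$.

\begin{proposition}[Balanced sheets]\label{prop:sheets}
There are $\rho,\sigma',\Phi$ and $u_1,\dots,u_Q$ satisfying \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:main}, such that $|\nabla^l(\Phi-\mathrm{id})|\leq Cr^{1+\sigma-l}$ on each $D$ for $0\leq l\leq3$, and
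\begin{gather}
\Bigl[\sum_a\nu_a\Bigr]=0\quad\text{on }\Gamma\setminus\{0\},\label{eq:balance}\\
\kappa\, r^{d-1}\dist(x,\Gamma)\leq|\omega(x)|\leq Cr^{d-1}\dist(x,\Gamma).\label{eq:thickness}
\end{gather}
\end{proposition}

\begin{proof}
Given $v\in\cX_{d+\sigma}$, define near the origin
\begin{equation}\label{eq:ansatz}
\xi=-\eta\,\frac{\nabla h}{|\nabla h|^2},\qquad \Phi=\mathrm{id}+\xi,\qquad
u_a\circ\Phi=c^D_a|h|+m+v_a^\perp\quad\text{on }D.
\end{equation}
The field $\xi$ is continuous and $|\nabla\xi|\leq Cr^\sigma$, so $\Phi$ is bi-Lipschitz on a small ball.
On $\Gamma$ all the $u_a$ equal $m\circ\Phi^{-1}$.
Since $\nabla H_a^D\cdot\xi=-\epsilon_Dc_a^D\eta$, we have
\begin{equation}\label{eq:expansion}
(u_a-H_a^D)\circ\Phi=v_a-\bigl(H_a^D(x+\xi)-H_a^D(x)-\nabla H_a^D(x)\cdot\xi\bigr),
\end{equation}
and the bracket is of second order in $v$.

Let $N$ be the unit normal of $\Gamma$ pointing into $\Omega^+$.
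We want to solve, with $t=1$, the equations
\begin{gather}
\Delta u_a=t\,\frac{\nabla^2u_a(\nabla u_a,\nabla u_a)}{1+t|\nabla u_a|^2}\quad\text{off }\Gamma,\label{eq:mse}\\
\Bigl[\sum_a\frac{\nabla u_a\cdot N}{\sqrt{1+t|\nabla u_a|^2}}\Bigr]=0,\qquad
\Bigl[\sum_a\frac{1-(1+t|\nabla u_a|^2)^{-1/2}}{t}\Bigr]=0\quad\text{on }\Gamma.\label{eq:junction}
\end{gather}
The two conditions in \eqref{eq:junction} are the $N$-component and the vertical component of \eqref{eq:balance}.
The remaining components then follow.
Indeed, if $\tau$ is tangent to $\Gamma$, then $A_a\cdot\tau=G(A_a)\,\partial_\tau u_a$, and $\partial_\tau u_a$ is the same for all sheets on both sides.

The equations extend smoothly to $t=0$, where the last one reads $[\frac12\sum_a|\nabla u_a|^2]=0$.
Replacing $v$ by $v_R=R^{-d}v(R\,\cdot)$ has the effect of replacing $t$ by $R^{2d-2}t$.
Now pull the equations back by $\Phi$, and divide the two conditions in \eqref{eq:junction} by $Q$ and $|\nabla h|$ respectively.
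We have the identities
\[
\Delta H_a^D=0,\qquad \sum_a\nabla H_a^D=0,\qquad \sum_a|\nabla H_a^D|^2=|\nabla h|^2,\qquad \sum_a\nabla H_a^D\cdot\nabla v_a=\nabla h\cdot\nabla\eta.
\]
Together with \eqref{eq:expansion}, they show that $v=0$ is a solution when $t=0$, and that the linearisation there is $L$.
On the annulus $\{1/2\leq r\leq2\}$ the system therefore takes the form
\[
Lv_R=F(v_R,R^{2d-2}).
\]
Here the interior components of $F$ are smooth functions of $x$, $t$ and the $2$-jet of $v_R$, and the junction components are smooth functions of $x$, $t$ and the one-sided $1$-jets.
Both $F$ and its derivative in the jet variables vanish at $(v_R,t)=(0,0)$.
Hence, on the set where $\|v_R\|_{C^{3,1/2}}\leq CR^\sigma$ and $R$ is small, $F$ has size at most $C(R^{2\sigma}+R^{2d-2})$ and Lipschitz constant at most $CR^\sigma$.
These bounds hold in $C^{1,1/2}$ for the interior components and in $C^{2,1/2}$ for the junction components.

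Write the unscaled system as $Lv=\mathcal N(v)$.
Put $\sigma''=\min\{2\sigma,2d-2\}$ and choose $\sigma'\in(\sigma,\sigma'')$ so that Lemma~\ref{lem:linear} applies with $\beta=d+\sigma'$.
Let $\chi_\rho$ be a standard cutoff equal to one on $B_{2\rho}$ and supported in $B_{4\rho}$, and consider
\[
v'\longmapsto L^{-1}\bigl(\chi_\rho\,\mathcal N(v^0+v')\bigr)
\]
on the closed unit ball of $\cX_{d+\sigma'}$.
It is well defined, because $\mathcal N$ preserves the required equalities between components.
Its values have norm at most $C\rho^{\sigma''-\sigma'}$ and its Lipschitz constant is at most $C\rho^\sigma$.
For small $\rho$ it has a fixed point $v'$.
As $Lv^0=0$, the function $v=v^0+v'$ solves the system in $B_{2\rho}$, and $\Phi(B_{2\rho})\supset B_\rho$.

The estimates for $\Phi$ and those in (ii) follow from \eqref{eq:ansatz} and \eqref{eq:expansion}.
Finally, $|h|$ is comparable to $r^{d-1}\dist(x,\Gamma_0)$ and $v^\perp$ vanishes on $\Gamma_0$, so $|v^\perp|\leq Cr^\sigma|h|$.
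By \eqref{eq:ansatz}, this gives the ordering in (i) and the estimate \eqref{eq:thickness}.
\end{proof}

The third result extends the normals of the sheets over $\Omega^+$, and those of the sheets over $\Omega^-$, to the whole ball.
We regard the extensions as vector fields on $B_\rho\times\R$ that do not depend on the last coordinate.

\begin{lemma}[An approximate calibration]\label{lem:fields}
For small $\rho$ there are bounded Borel fields $X_a^\pm:B_\rho\to\R^{n+1}$, $1\leq a\leq Q$, such that
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $\dv X_a^\pm=0$ in the sense of distributions, and $\sum_aX_a^+=\sum_aX_a^-$;
\item $X_a^\pm=\nu_a$ on $\Omega^\pm$, and $X_a^\pm$ is continuous at every point of $\overline{\Omega^\pm}\cap B_\rho$;
\item $|X_a^\pm-e_{n+1}|\leq Cr^{d-1}$ and $|X_a^\pm|\leq1+\Lambda$, where $\Lambda:=Cr^{d-2+\sigma}|\omega|$.
\end{enumerate}
\end{lemma}

\begin{proof}
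We first treat the model.
Since $h$ increases along the integral curves of $\nabla h$, each maximal curve meets at most one component $D$ of $\{h>0\}$.
If the curve through $x$ meets such a $D$, set $k^+(x)=c^D$.
Otherwise let $k^+(x)$ be one fixed vector among the $c^D$.
Define $k^-$ in the same way, using the components of $\{h<0\}$ and the vectors $-c^D$.
Then $|k^\pm|=1$ and $\sum_ak_a^\pm=0$.
The set of points whose curve meets $D$ is an open cone containing $\overline D\setminus\{0\}$, so $k_a^{\epsilon_D}\nabla h=\nabla H_a^D$ on a conical neighbourhood of $\overline D\setminus\{0\}$.
Moreover $\dv(k_a^\pm\nabla h)=0$, because $k^\pm$ is constant along the flow of the divergence-free field $\nabla h$.
Here and below the origin is removable, since the fields are bounded.

Next consider the remainder $b_a^\pm=A_a-k_a^\pm\nabla h$ on $\Omega^\pm$.
For small $\rho$ it equals $A_a-\nabla H_a^D$ on $\Phi(D)$.
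It is therefore divergence-free, and $|\nabla^lb_a^\pm|\leq Cr^{d-1+\sigma-l}$ for $l\leq2$.
View it as a closed $(n-1)$-form, pull it back by $\Phi$ to the cone $D$, apply the radial homotopy operator of the Poincar\'e lemma, and push the result forward.
This gives a primitive on $\Omega^\pm$ whose derivatives of order $l\leq2$ are $O(r^{d+\sigma-l})$.
After rescaling, $\Gamma$ is uniformly $C^3$ in each dyadic annulus.
Using a dyadic partition of unity we can thus extend the primitive to the punctured ball with the same bounds.
Its exterior derivative is a divergence-free $C^1$ extension of $b_a^\pm$, which we denote by the same symbol.

The field $E=\sum_a(b_a^+-b_a^-)$ is divergence-free, and it vanishes on $\Gamma$ by \eqref{eq:balance}.
Hence $E1_{\Omega^+}$ and $E1_{\Omega^-}$ are locally Lipschitz and divergence-free.
Set
\[
A_a^\pm=k_a^\pm\nabla h+b_a^\pm\mp\tfrac1QE\,1_{\Omega^\mp}.
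\]
These fields are divergence-free, $A_a^\pm=A_a$ on $\Omega^\pm$, and $\sum_aA_a^+=\sum_aA_a^-$.
The difference $A_a^\pm-k_a^\pm\nabla h$ is $O(r^{d-1+\sigma})$ and its gradient is $O(r^{d-2+\sigma})$.

It remains to choose the vertical components.
Let
\[
\delta=\sum_aG(A_a^+)-\sum_aG(A_a^-).
\]
We have $G(A)=1-\frac12|A|^2+O(|A|^4)$ and $|k^+|=|k^-|$, so the leading terms cancel and $|\delta|\leq Cr^{2d-2+\sigma}$.
On a conical neighbourhood of $\Gamma_0\setminus\{0\}$ both $k^+$ and $k^-$ are locally constant.
There $\delta$ is locally Lipschitz, and the same cancellation gives $|\nabla\delta|\leq Cr^{2d-3+\sigma}$.
Also $\delta=0$ on $\Gamma$, by \eqref{eq:balance}.
Combining these facts with \eqref{eq:thickness}, we get
\[
|\delta|\leq Cr^{2d-3+\sigma}\dist(x,\Gamma)\leq Cr^{d-2+\sigma}|\omega|.
\]
The fields
\[
X_a^\pm=\bigl(-A_a^\pm,\ G(A_a^\pm)\mp\tfrac1Q\delta\,1_{\Omega^\mp}\bigr)
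\]
now have all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the sheets given by Proposition~\ref{prop:sheets}.
By (i) and \eqref{eq:thickness}, $T$ is regular over $\Omega^+\cup\Omega^-$ and has a classical singularity over each point of $\Gamma\setminus\{0\}$.
By (ii), its tangent cone at the origin is the horizontal plane with multiplicity $Q$.
Only (iii) remains to be proved.
We choose $\rho$ so small that the sheets and the fields of Lemma~\ref{lem:fields} are defined over $B_{2\rho}$, and we write points of $B_\rho\times\R$ as $(x,y)$.

\medskip
\noindent\emph{Step 1: Competitors as $\Z_p$-valued functions.}
Up to a global sign, $T$ is the boundary mod $p$ of the $\Z_p$-valued function
\[
\theta_T(x,y)=\pm\#\{a:u_a(x)<y\},\qquad x\in\Omega^\pm.
\]
No boundary arises over $\Gamma$, because $Q=-Q$ in $\Z_p$.
A competitor differs from $T$ by a compactly supported cycle mod $p$.
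Since the cylinder is convex, this cycle bounds mod $p$.
Thus a competitor of finite mass is the boundary of a function $\theta:B_\rho\times\R\to\Z_p$ which equals $\theta_T$ outside a compact set and whose level sets have locally finite perimeter (see \cite[4.2.26]{Fed69} and \cite{MaS18}).
Its mass mod $p$ is
\[
\bM(\theta)=\int_{J_\theta}|\theta^+-\theta^-|_p\,d\cH^n,
\]
where $J_\theta$ is the jump set and $|\cdot|_p$ is the distance from $0$ in $\Z_p$.
We must show that $\bM(\theta)\geq\bM(\theta_T)$.

View $\Z_p$ as a cycle with $2Q$ directed edges $e=(a,\pm)$, $1\leq a\leq Q$, where $(a,\pm)$ runs from $\pm(a-1)$ to $\pm a$.
The edges form two directed paths from $0$ to $Q$, one positive and one negative.
Write $X_e=X_a^\pm$.
At each point of $J_\theta$ choose, measurably, a shortest path in the cycle between the two traces of $\theta$.
Let $J_e$ be the set where this path uses $e$.
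On $J_e$ let $\nu_e$ be the unit normal for which crossing $J_\theta$ in the direction $\nu_e$ traverses $e$ forwards.
Then $\bM(\theta)=\sum_e\cH^n(J_e)$.
For $\theta_T$, the set $J_{(a,\pm)}$ is the graph of $u_a$ over $\Omega^\pm$, and $\nu_{(a,\pm)}=\nu_a$.

Call a point of $J_e$, $e=(a,\pm)$, \emph{matched} if it lies over $\overline{\Omega^\pm}$, and \emph{steep} if $\nu_e\cdot e_{n+1}\leq\frac12$.
Define the excess
\[
\cE=\sum_e\int_{J_e\cap\{\text{matched}\}}|\nu_e-X_e|^2\,d\cH^n+\sum_e\cH^n\bigl(J_e\cap\{\text{steep}\}\bigr).
\]

\medskip
\noindent\emph{Step 2: The calibration inequality.}
Let $X_e^\varepsilon$ be a mollification of $X_e$.
By Lemma~\ref{lem:fields}(i), there are smooth divergence-free fields $\Xi_i$, $i\in\Z_p$, whose increment along each edge $e$ is $X_e^\varepsilon$.
Apply the divergence theorem to $\Xi_i$ and the compactly supported function $1_{\{\theta=i\}}-1_{\{\theta_T=i\}}$, and sum over $i$.
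This shows that
\[
\sum_e\int_{J_e}X_e^\varepsilon\cdot\nu_e\,d\cH^n
\]
takes the same value for $\theta$ as for $\theta_T$.
By Lemma~\ref{lem:fields}(ii), this value tends to $\bM(\theta_T)$ as $\varepsilon\to0$.

We estimate $1-X_e^\varepsilon\cdot\nu_e$ pointwise, for small $\rho$.
At steep points it is at least $\frac14$.
At matched points it converges to $\frac12|\nu_e-X_e|^2$.
At all points it is at least $-\Lambda-o(1)$.
Letting $\varepsilon\to0$, we obtain
\begin{equation}\label{eq:calibration}
\bM(\theta)-\bM(\theta_T)\geq\tfrac18\,\cE-\sum_e\int_{J_e'}\Lambda\,d\cH^n,
\end{equation}
where $J_e'$ consists of the points of $J_e$ that are neither matched nor steep.

\medskip
\noindent\emph{Step 3: Vertical lines and thickness.}
By the slicing theory for $BV$ functions \cite[Section~3.11]{AFP00}, for almost every $x$ the function $\theta(x,\cdot)$ has finitely many jumps.
They occur where the vertical line meets $J_\theta$, and they determine an edge path from $0$ to $Q$.
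An edge is traversed backwards exactly when $\nu_e\cdot e_{n+1}<0$.
Let $\ell(x)$ be the length of this path, let $\ell_s(x)$ be the number of its steps that are steep, and put $Z=\{\ell_s\geq1\}$.

A forward step increases $|\theta|_p$ by one, and a backward step decreases it by one and is steep.
Hence $\ell\leq Q+2\ell_s$.
The area formula gives $\int\ell_s\,dx\leq\cE$, so
\begin{equation}\label{eq:badlines}
\int_Z\ell\,dx\leq(Q+2)\,\cE.
\end{equation}
If $x\notin Z$, every step is forward, so the path is one of the two directed paths from $0$ to $Q$.
Let $U$ be the set of $x\in\Omega^\pm\setminus Z$ for which this path has sign $\mp$.
These are the lines on which the competitor has reversed all the sheets.
If $x\notin U\cup Z$, all the crossings are matched.
The vertical projection has Jacobian at least $\frac12$ on $J_e'$, so \eqref{eq:calibration} and \eqref{eq:badlines} give, for small $\rho$,
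\begin{equation}\label{eq:reduced}
\bM(\theta)-\bM(\theta_T)\geq\tfrac1{16}\,\cE-C\int_Ur^{d-2+\sigma}|\omega|\,dx.
\end{equation}

Define $s:\Z_p\to\R$ by $s(0)=s(Q)=0$ and $s(\pm a)=\pm1$ for $1\leq a\leq Q-1$, and set
\[
w(x)=\int_\R s(\theta(x,y))\,dy,\qquad z=w-\omega.
\]
For $\theta_T$ the same integral gives $\omega$.
Thus $z$ is a bounded $BV$ function with compact support in $B_\rho$.
For $x\notin Z$, either $w(x)=0$ or $w(x)$ has the sign of the path.
Therefore $w\omega\leq0$ on $U$, and
\begin{equation}\label{eq:reversal}
|z|\geq|\omega|\quad\text{on }U.
\end{equation}

Let $s_e$ be the increment of $s$ along $e$, and let $\nu_e'$ be the horizontal part of $\nu_e$.
The distributional gradient $Dw$ is the vertical projection of the measure $\sum_es_e\nu_e'\,\cH^n|_{J_e}$.
The steep points contribute a measure of total variation at most $\cE$.
By the area formula, the other points contribute the density
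\[
\sum s_e\,\frac{\nu_e'}{\nu_e\cdot e_{n+1}},
\]
where the sum runs over the non-steep crossings of the line above $x$.
This density is bounded by $2\ell(x)$.
If $x\notin U\cup Z$, replacing each $\nu_e$ by $X_e=\nu_a$ turns it into $\nabla\omega(x)$, so it differs from $\nabla\omega(x)$ by at most $C\sum_e|\nu_e-X_e|$.
Using \eqref{eq:badlines} on $Z$, we conclude that there are a function $f\geq0$ and a measure $\mu\geq0$ with
\begin{equation}\label{eq:Dz}
|Dz|\leq f\,dx+C1_U\,dx+\mu,\qquad \int_{B_\rho}f^2\,dx+\mu(B_\rho)\leq C\cE.
\end{equation}

\medskip
\noindent\emph{Step 4: A Hardy inequality.}
We claim that
\begin{equation}\label{eq:hardy}
\int_Ur^{d-2+\sigma}|\omega|\,dx\leq C\rho^\sigma\,\cE.
\end{equation}
Consider the $C^1$ function of two variables
\[
\Psi(z,\omega)=\begin{cases}2z^2-z^4/\omega^2&\text{if }|z|<|\omega|,\\ \omega^2&\text{if }|z|\geq|\omega|.\end{cases}
\]
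It satisfies
\[
0\leq\Psi\leq\omega^2,\qquad \omega\,\partial_\omega\Psi\geq0,\qquad |\partial_z\Psi|\leq4\sqrt\Psi\leq4|\omega|.
\]
By \eqref{eq:reversal}, on $U$ we have $\partial_\omega\Psi=2\omega$ and $\partial_z\Psi=0$.
In particular, the term $C1_U$ in \eqref{eq:Dz} drops out when we differentiate $\Psi=\Psi(z(x),\omega(x))$.
The chain rule in $BV$ gives
\[
D\Psi=\partial_\omega\Psi\,\nabla\omega\,dx+\lambda,\qquad |\lambda|\leq4\sqrt\Psi\,f\,dx+4|\omega|\,\mu.
\]

On $\Omega^+\cup\Omega^-$ define
\[
Y=r^{\sigma-2}\bigl(Kx+\sgn(\omega)\,r^{2-d}\nabla h\bigr).
\]
Since $\dv(r^{\sigma-2}x)=(n-2+\sigma)r^{\sigma-2}$, we can fix $K$ so that $\dv Y\geq r^{\sigma-2}$.
On $\Phi(D)$ we have $\omega=(c_Q^D-c_1^D)h+O(r^{d+\sigma})$, and this expansion can be differentiated.
By Euler's identity, $\sgn(\omega)\,x\cdot\nabla\omega\geq-Cr^{d+\sigma}$.
For small $\rho$ we also have $\nabla h\cdot\nabla\omega\geq\kappa r^{2d-2}$.
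Hence, after decreasing $\rho$ and $\kappa$,
\[
\sgn(\omega)\,Y\cdot\nabla\omega\geq\kappa\,r^{d-2+\sigma},\qquad |Y|\leq Cr^{\sigma-1}.
\]

The field $\Psi Y$ vanishes near $\partial B_\rho$.
Because $\Psi\leq\omega^2$, it has zero trace on $\Gamma$ and is $O(r^{2d-1+\sigma})$ at the origin.
The divergence theorem on $\Omega^+$ and on $\Omega^-$ therefore yields
\begin{align*}
\int r^{\sigma-2}\Psi\,dx+2\kappa\int_Ur^{d-2+\sigma}|\omega|\,dx
&\leq C\int r^{\sigma-1}\sqrt\Psi\,f\,dx+C\int r^{\sigma-1}|\omega|\,d\mu\\
&\leq\frac12\int r^{\sigma-2}\Psi\,dx+C\rho^\sigma\int f^2\,dx+C\rho^{d-1+\sigma}\mu(B_\rho).
\end{align*}
With \eqref{eq:Dz}, this proves \eqref{eq:hardy}.

Finally, \eqref{eq:reduced} and \eqref{eq:hardy} give
\[
\bM(\theta)-\bM(\theta_T)\geq\bigl(\tfrac1{16}-C\rho^\sigma\bigr)\cE.
\]
The constant does not depend on $\theta$, so $T$ is minimising once $\rho$ is small.
\end{proof}

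\paragraph{Loss of smoothness at the branch point.}

To prove Theorem~\ref{thm:branch} we apply Theorem~\ref{thm:main} with $d=2$.
The next lemma turns a smooth covering of the support into a decay rate.

\begin{lemma}[Smooth coverings]\label{lem:cover}
Let $T$ be given by Theorem~\ref{thm:main} with $d=2$.
Let $j\in\{2,3\}$ satisfy $j<2+\sigma$, and let $0<\alpha\leq1$.
Suppose that, near the origin, $\spt T$ is contained in a finite union of properly embedded $C^{j,\alpha}$ hypersurfaces.
Then $u_a-H_a^D=O(r^{j+\alpha})$ on $\Phi(D)$ for all $a$ and $D$.
\end{lemma}

\begin{proof}
Fix $a$ and $D$, and call the hypersurfaces $\Sigma_i$.
Near the origin they cover the graph of $u_a|_{\Phi(D)}$ by finitely many relatively closed sets.
The relative interiors of these sets have dense union.
Let $O_i\subset\Phi(D)$ be their projections, and discard those $i$ for which $0\notin\overline{O_i}$.

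Each remaining $\Sigma_i$ passes through the origin with horizontal tangent plane.
So it is locally the graph of a $C^{j,\alpha}$ function $f_i$, and $f_i=u_a$ on $O_i$ near $0$.
By Theorem~\ref{thm:main}(ii), all derivatives of $u_a-H_a^D$ of order at most $j$ tend to zero at the origin.
Thus the $j$-jet of $f_i-H_a^D$ vanishes there.
It follows that $|\nabla^j(u_a-H_a^D)|\leq Cr^\alpha$ near the origin, first on $\bigcup_iO_i$ and then, by density, on $\Phi(D)$.
Integrating $j$ times along the curves $t\mapsto\Phi(tx)$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
Write $p=2Q$, so that $Q\geq3$.

\medskip
\noindent\emph{Case \textup{(i)}: A logarithmic resonance.}
Take $h=x_1x_2$, $\sigma=\frac32$ and $v^0=0$.
On all four quadrants use the same vector
\[
c=\frac{(-1,\dots,-1,Q-1)}{\sqrt{Q(Q-1)}},\qquad\text{for which}\qquad S:=\sum_ac_a^3=\frac{Q-2}{\sqrt{Q(Q-1)}}\neq0.
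\]
Let $W=\sum_au_a$.
Since $\sum_aH_a^D=0$, a covering by $C^{3,1}$ surfaces would give $W=O(r^4)$, by Lemma~\ref{lem:cover}.
We show that this is impossible.

By the minimal surface equation and \eqref{eq:balance}, the field $\sum_aA_a$ is divergence-free in $B_\rho$.
So $\Delta W=\dv F$, where $F=\sum_a(\nabla u_a-A_a)$.
We have
\[
\nabla u_a-A_a=\tfrac12|\nabla u_a|^2\nabla u_a+O(r^5),\qquad \nabla u_a=\sgn(\omega)\,c_a\nabla h+O(r^{1+\sigma}).
\]
Moreover $|\nabla h|=r$, and $\sgn\omega=\sgn h$ except at points within distance $Cr^{1+\sigma}$ of the axes.
Consequently
\[
F=\frac S2\,r^2\,\nabla|h|+F_1,\qquad \int_{\{R<r<2R\}}|F_1|\,dx\leq CR^{5+\sigma}.
\]

In polar coordinates $(r,\phi)$, let $\psi=\zeta(r)\,r^{-4}\cos4\phi$.
Here $\zeta$ is a standard cutoff equal to one on $[\varepsilon,\rho/4]$ and supported in $[\varepsilon/2,\rho/2]$.
Then
\begin{equation}\label{eq:test}
-\int W\Delta\psi\,dx=\int F\cdot\nabla\psi\,dx.
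\end{equation}
The function $\Delta\psi$ is supported in the two cutoff annuli, where it is $O(r^{-6})$.
If $W=O(r^4)$, the left-hand side of \eqref{eq:test} therefore stays bounded as $\varepsilon\to0$.
On the right-hand side, the contributions of $F_1$ and of the two cutoff annuli are bounded too.
Since $|h|=\frac12r^2|\sin2\phi|$, the remaining contribution is $\log(\rho/4\varepsilon)$ times
\[
\frac S2\int_0^{2\pi}\Bigl(-4|\sin2\phi|\cos4\phi-2\,\partial_\phi|\sin2\phi|\,\sin4\phi\Bigr)d\phi
=2S\int_0^{2\pi}|\sin2\phi|\cos4\phi\,d\phi=-\frac{8S}3.
\]
As $S\neq0$, this is a contradiction.

\medskip
\noindent\emph{Case \textup{(ii)}: Non-integer degrees.}
For $\varepsilon>0$ take
\[
h=x_1^2-\bigl(1+(n-2)\varepsilon\bigr)x_2^2+\varepsilon(x_3^2+\dots+x_n^2).
\]
This polynomial is harmonic, and $\nabla h\neq0$ away from the origin.
The set $D=\{h>0\}$ is connected because $n\geq3$.
Hence the first Dirichlet eigenvalue of $D\cap S^{n-1}$ is simple.
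It equals $2n$, with eigenfunction $h$, and so the second eigenvalue $\lambda_2(\varepsilon)$ is larger than $2n$.

The function
\[
\sgn(x_1)\,\bigl(x_1^2-(1+(n-2)\varepsilon)x_2^2\bigr)_+
\]
vanishes outside $D$, and it is orthogonal to $h$ on the sphere because it is odd in $x_1$.
As $\varepsilon\to0$ its Rayleigh quotient tends to that of $(x_1^2-x_2^2)_+$, which is $2n$.
Therefore $\lambda_2(\varepsilon)\to2n$.
Define $\sigma>0$ by $(2+\sigma)(n+\sigma)=\lambda_2(\varepsilon)$, and choose $\varepsilon$ so small that $\sigma<\alpha$.
Since $\lambda_2$ is continuous in $\varepsilon$, every sufficiently small $\sigma>0$ arises in this way.
The second eigenfunction extends to a nonzero harmonic function $\varphi$ on $D$, homogeneous of degree $2+\sigma$ and vanishing on $\partial D$.

Choose $c^D$ with distinct entries, and choose the other vectors of the model arbitrarily.
As $Q\geq3$, there is a nonzero $q\in\R^Q$ orthogonal to $\one$ and $c^D$.
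Let $v^0=\varphi q$ on $D$ and $v^0=0$ elsewhere.
Theorem~\ref{thm:main} gives a minimiser $T$ with
\[
(u_a-H_a^D)\circ\Phi=q_a\varphi+O(r^{2+\sigma'})\quad\text{on }D,\qquad \sigma'>\sigma.
\]
If $q_a\neq0$, the right-hand side is not $O(r^{2+\alpha})$.
By Lemma~\ref{lem:cover}, $\spt T$ is not contained near the origin in any finite union of properly embedded $C^{2,\alpha}$ hypersurfaces.

In both cases the origin is the only flat singular point, by Theorem~\ref{thm:main}.
It is a branch point because minimal graphs are smooth.
\end{proof}

\begin{thebibliography}{DHMSS22}

\bibitem[ADN64]{ADN64}
S.~Agmon, A.~Douglis and L.~Nirenberg,
\emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II},
Comm. Pure Appl. Math. \textbf{17} (1964), 35--92.

\bibitem[AFP00]{AFP00}
L.~Ambrosio, N.~Fusco and D.~Pallara,
\emph{Functions of Bounded Variation and Free Discontinuity Problems},
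Oxford University Press, 2000.

\bibitem[Bra91]{Bra91}
K.~A.~Brakke,
\emph{Minimal cones on hypercubes},
J. Geom. Anal. \textbf{1} (1991), 329--338.

\bibitem[CHS84]{CHS84}
L.~Caffarelli, R.~Hardt and L.~Simon,
\emph{Minimal surfaces with isolated singularities},
Manuscripta Math. \textbf{48} (1984), 1--18.

\bibitem[DHMSS22]{DHMSS22}
C.~De~Lellis, J.~Hirsch, A.~Marchese, L.~Spolaor and S.~Stuvard,
\emph{Fine structure of the singular set of area minimizing hypersurfaces modulo $p$},
preprint, 2022.

\bibitem[Fed69]{Fed69}
H.~Federer,
\emph{Geometric Measure Theory},
Springer, 1969.

\bibitem[FHLS22]{FHLS22}
J.~Fischer, S.~Hensel, T.~Laux and T.~M.~Simon,
\emph{Local minimizers of the interface length functional based on a concept of local paired calibrations},
preprint, 2022.

\bibitem[KMW26]{KMW26}
B.~Krummel, P.~Minter and N.~Wickramasekera,
\emph{A branch set stratification for stationary varifolds with epsilon-regularity},
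preprint, 2026, arXiv:2606.01511.

\bibitem[LM94]{LM94}
G.~Lawlor and F.~Morgan,
\emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms},
Pacific J. Math. \textbf{166} (1994), 55--83.

\bibitem[Luc26]{Luc26}
M.~Luchese,
\emph{Sheetwise stationarity for stationary unions of $C^{1,\alpha}$ graphs},
preprint, 2026, arXiv:2611.26148.

\bibitem[MaS18]{MaS18}
A.~Marchese and S.~Stuvard,
\emph{On the structure of flat chains modulo $p$},
Adv. Calc. Var. \textbf{11} (2018), 309--323.

\bibitem[MP78]{MP78}
V.~G.~Maz'ya and B.~A.~Plamenevskii,
\emph{Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary},
Math. Nachr. \textbf{81} (1978), 25--82.

\bibitem[MS26]{MS26}
P.~Minter and S.~Stanbury,
\emph{Area minimising hypersurfaces mod $p$ do not admit immersed branch points},
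preprint, 2026, arXiv:2603.03100.

\bibitem[MW24]{MW24}
P.~Minter and N.~Wickramasekera,
\emph{A structure theory for stable codimension $1$ integral varifolds with applications to area minimising hypersurfaces mod $p$},
J. Amer. Math. Soc. \textbf{37} (2024), 861--927.

\bibitem[SSS25]{SSS25}
A.~Skorobogatova, L.~Spolaor and S.~Stuvard,
\emph{Structure of two-dimensional mod$(q)$ area-minimizing currents near flat singularities: the codimension one case},
preprint, 2025.

\bibitem[SW07]{SW07}
L.~Simon and N.~Wickramasekera,
\emph{Stable branched minimal immersions with prescribed boundary},
J. Differential Geom. \textbf{75} (2007), 143--173.

\bibitem[Whi79]{Whi79}
B.~White,
\emph{The structure of minimizing hypersurfaces mod $4$},
Invent. Math. \textbf{53} (1979), 45--58.

\bibitem[Whi86]{Whi86}
B.~White,
\emph{A regularity theorem for minimizing hypersurfaces modulo $p$},
Proc. Sympos. Pure Math. \textbf{44}, Amer. Math. Soc., 1986, 413--427.

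\end{thebibliography}
\end{document}
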